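\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathbb{N}}

\begin{document}
\title[Koopman operators outside $L^2$]{Koopman operators outside $L^{2}$: entropy and the Poisson-Orlicz norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On $L^{2}$, the Koopman operator of an ergodic transformation does not determine its entropy. We show that this is peculiar to the exponent $2$. If $1\le p<\infty$, $p\neq2$, and two ergodic probability preserving transformations have similar Koopman operators on $L^{p}$, then each of them is a factor of a finite extension of the other. Hence entropy is an $L^{p}$-spectral invariant, and a Bernoulli shift is determined by the similarity class of its operator. The conclusion persists on $L^{2}$ for spectral isomorphisms that respect convergence in measure. We also deduce that topological entropy is a similarity invariant of the Koopman operator on continuous functions.

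In infinite measure, we prove the same rigidity for the Poisson-Orlicz space $L^{\Phi}(\mu)$, together with a converse to Urbanik's theorem: every equivariant embedding of $L^{\Phi}(\mu)$ into the $L^{1}$-space of a probability preserving system produces an equivariant point process.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The context: what a Koopman operator remembers}

Let $(X,\mathcal{A},\mu,T)$ be a measure preserving system and $U_{T}f:=f\circ T$ its Koopman operator. When $\mu$ is infinite, Roy \cite{Roy} proposes to study $U_{T}$ on the Orlicz space
\[
L^{\Phi}(\mu)=\Big\{ f:\int_{X}\min(|f|,|f|^{2})\,d\mu<\infty\Big\} =L^{1}(\mu)+L^{2}(\mu).
\]
By a theorem of Urbanik, the compensated Poisson integral $I_{1}$ embeds this space into the $L^{1}$-space of the Poisson suspension, and the \emph{Poisson-Orlicz norm} $\|f\|_{*}:=\|I_{1}(f)\|_{1}$ is equivalent to the usual Orlicz norms. Roy expresses three properties of $T$ as convergence statements in this norm: the absence of an absolutely continuous invariant probability, zero type, and being remotely infinite.

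These criteria survive any equivalent renorming. They lead to a general question: how much of $T$ is determined by $U_{T}$, when the norm is only given up to equivalence?

\begin{defn*}
Let $(X,\mu,T)$ and $(Y,\nu,S)$ be two systems. An \emph{intertwiner} is a linear map $A$ from functions on $X$ to functions on $Y$ such that $AU_{T}=U_{S}A$. It is an \emph{embedding} if $a\|f\|\le\|Af\|\le b\|f\|$ for some $0<a\le b<\infty$. The systems are \emph{similar on $L^{p}$} if there is a bounded invertible intertwiner $L^{p}(\mu)\to L^{p}(\nu)$, and likewise for other function spaces.
\end{defn*}

For probability measures, similarity on $L^{2}$ is von Neumann's spectral isomorphism. It retains little: all Bernoulli shifts are spectrally isomorphic, and it took Kolmogorov's entropy to tell them apart. At the other extreme, a surjective \emph{isometric} intertwiner on $L^{p}$, $p\neq2$, comes from an isomorphism of the systems, by the Banach-Lamperti theorem \cite{Lam}. Bounded intertwiners have no such description. For an irrational rotation they are the Fourier multipliers of $L^{p}$, which for $p>1$ include singular integrals.

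We prove that they nevertheless determine the dynamics, up to the following relation.

\begin{defn*}
An \emph{$n$-point extension} of $(Y,\nu,S)$ is a transformation $(y,i)\mapsto(Sy,\sigma_{y}(i))$ of $Y\times\{1,\dots,n\}$, where the $\sigma_{y}$ are permutations and the fibers carry the uniform probability. We call $T$ a \emph{virtual factor} of $S$, of \emph{degree} $n$, if $(X,c\mu,T)$ is a factor of an $n$-point extension of $S$ for some $0<c<\infty$. For probability measures, $c=1$.
\end{defn*}

\subsection{Entropy is a spectral invariant for $p\neq2$}

Our main result is the following (Theorem \ref{thm:main}).

\begin{thm*}
Let $T$ and $S$ be ergodic probability preserving automorphisms, and let $1\le p<\infty$, $p\neq2$. If an intertwiner $A:L^{p}(\mu)\to L^{p}(\nu)$ satisfies $a\|f\|_{p}\le\|Af\|_{p}\le b\|f\|_{p}$ with $a>0$, then $T$ is a virtual factor of $S$, of a degree $n$ such that
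\[
n^{\left|\frac{1}{p}-\frac{1}{2}\right|}\le\frac{b}{a}.
\]
\end{thm*}

In particular (Corollary \ref{cor:entropy}):

\begin{thm*}
Ergodic probability preserving automorphisms that are similar on $L^{p}$, for one such $p$, have the same entropy. If one of them is a Bernoulli shift, they are isomorphic.
\end{thm*}

Very little beyond $L^{2}$ is needed. Theorem \ref{thm:soft} produces a virtual factor from any intertwiner of $L^{2}$ that respects convergence in measure on bounded sets. Thus, given a spectral isomorphism between ergodic systems of different entropies, either it or its inverse sends some bounded function to a function with no moment of order greater than $2$ (Corollary \ref{cor:moments}). The result also extends to Orlicz spaces on either side of $L^{2}$ (Corollary \ref{cor:orlicz}), and it has a topological counterpart (Theorem \ref{thm:top}):

\begin{thm*}
If two homeomorphisms of compact metrizable spaces have similar Koopman operators on the spaces of continuous functions, they have the same topological entropy.
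\end{thm*}

\subsection{The Poisson-Orlicz norm and infinite measure}

For the space from which we started, the answer is as follows (Theorem \ref{thm:PO}).

\begin{thm*}
If two ergodic automorphisms preserving infinite measures are similar on $L^{\Phi}$, then each is a virtual factor of the other.
\end{thm*}

So the operator on $L^{\Phi}(\mu)$ determines the asymptotic type of a rationally ergodic transformation. It also determines whether the Krengel and Poisson entropies are zero, positive and finite, or infinite. Moreover, the point process in Urbanik's embedding cannot be avoided (Theorem \ref{thm:converse}):

\begin{thm*}
Let $T$ be ergodic, $\mu$ infinite and $\nu$ a probability. If there is an intertwining embedding of $L^{\Phi}(\mu)$ into $L^{1}(\nu)$, then $(Y,\nu,S)$ carries an equivariant simple point process on $X$ of intensity $c\mu$, for some $0<c<\infty$.
\end{thm*}

Section \ref{sec:examples} shows that the main theorem is optimal in three respects. The exponent in the degree bound is sharp. Similar systems need not be factors of each other. And they need not have a common finite extension.

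\subsection{Earlier work and method}

The closest dynamical results we know are the following. Iwanik \cite{Iwa} proved that positive entropy forces infinite multiplicity on $L^{p}$ for $p>1$. Kerr and Li \cite{KL}, building on Glasner and Weiss \cite{GW}, characterized positive topological entropy by the presence of $\ell^{1}$-bases in orbits of continuous functions, so that its \emph{positivity} is a similarity invariant. Fr\k{a}czek and Lema\'nczyk \cite{FL} showed that systems intertwined in both directions by Markov operators with dense range need not be factors of each other. To our knowledge, the value of the entropy had not been shown to be a similarity invariant.

Our tool is the \emph{quadratic variation} of $A$, a limit of averages of the sums $\sum_{E}|A1_{E}|^{2}$ over finer and finer partitions. Extracting a positive operator from an isomorphism by means of square functions is an idea from Banach space theory, due to Johnson, Maurey, Schechtman and Tzafriri \cite{JMST} and developed by Kalton \cite{Kal93}. We show that the limit can be chosen equivariant, and that its atoms then form a finite extension of $S$. For $p=1$, operators are themselves given by random measures, whose atoms detect embeddings (Kalton \cite{Kal78}, see also \cite{ES}). The qualitative statement for $p=1$ could be derived from that work, and our proof of Theorem \ref{thm:PO} adapts its idea. We prove what we need of both techniques.

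\section{Background on extensions and square functions}

\subsection{Conventions}

Measure spaces are standard and $\sigma$-finite, and transformations are invertible and measure preserving. Scalars may be real or complex. The measure $\mu$ is non-atomic, and so is $\nu$ in statements where the two systems play symmetric roles.

We fix a topological model of $(X,\mu,T)$. Take a countable generating family $\mathcal{G}$ of sets of finite measure that covers $X$ and is invariant under $T^{\pm1}$. The map $x\mapsto(1_{G}(x))_{G\in\mathcal{G}}$ carries the system to $\{0,1\}^{\mathcal{G}}$, from which we remove the point $0$ if $\mu$ is infinite. We may thus assume that:
\begin{itemize}
\item $X$ is a separable, locally compact, totally disconnected metric space, compact if $\mu$ is finite;
\item $T$ is a homeomorphism and $\mu$ is a Radon measure.
\end{itemize}
Let $\CC$ be the countable ring of compact open sets and $\mathcal{S}$ the linear span of their indicators. By compactness, every finitely additive map $\CC\to[0,\infty)$ extends uniquely to a Radon measure.

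A \emph{fine sequence of partitions} of $C\in\CC$ is a refining sequence $(P_{k})$ of finite partitions of $C$ into elements of $\CC$ whose diameters tend to $0$ uniformly. If $\rho$ is a finite non-atomic measure on $C$, then $\max_{E\in P_{k}}\rho(E)\to0$. If $(\rho_{y})$ is a measurable family of measures on $C$, then $(y,x)\mapsto\rho_{y}(\{x\})$ is measurable, being the limit of the masses of the cells containing $x$.

\begin{rem}
Invertibility is no real restriction. An intertwining embedding between two endomorphisms extends to their natural extensions, with the same bounds, by $U_{T}^{-n}f\mapsto U_{S}^{-n}Af$.
\end{rem}

\subsection{Equivariant countable sets}

\begin{lem}\label{lem:sets}
Assume $T$ is ergodic. Let $Z\subset Y\times X$ be a Borel set with countable sections $Z(y)$ such that $Z(Sy)=TZ(y)$ a.e. Assume that the measure
\[
m(C):=\int_{Y}\#(Z(y)\cap C)\,\nu(dy)
\]
is non-zero, finite on $\CC$ and absolutely continuous with respect to $\mu$. Then $m=c\mu$ with $0<c<\infty$.

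If the invariant set $Y_{n}:=\{y:\#Z(y)=n\}$ has positive measure for some $1\le n<\infty$, then $T$ is a virtual factor of degree $n$ of the restriction of $S$ to $Y_{n}$.
\end{lem}

\begin{proof}
The measure $m$ is $T$-invariant, so its density is invariant, hence constant. For the second claim, apply the first to $Z\cap(Y_{n}\times X)$. On $Y_{n}$, enumerate $Z(y)=\{x_{1}(y),\dots,x_{n}(y)\}$ measurably and define $\sigma_{y}$ by $Tx_{i}(y)=x_{\sigma_{y}(i)}(Sy)$. Then $(y,i)\mapsto x_{i}(y)$ is equivariant and carries the measure of the extension to a multiple of $\mu$.
\end{proof}

When $T$ and $S$ are ergodic, the extension in the definition of a virtual factor can be taken ergodic. Indeed, it has finitely many ergodic components. Each is a finite extension of $S$, and its image in $X$ is a multiple of $\mu$.

\subsection{Square functions}

For a finite family $F=(f_{i})$ of functions and a linear map $A$, write
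\[
|F|:=\Big(\sum_{i}|f_{i}|^{2}\Big)^{1/2},\qquad AF:=(Af_{i}),\qquad\|F\|_{p}:=\big\| |F|\big\|_{p}.
\]
Let $\gamma_{i}$ be independent standard Gaussian variables, real or complex according to the scalars. At each point, $\sum\gamma_{i}f_{i}$ has the law of $|F|\gamma_{1}$. Fubini's theorem gives the classical identity of Marcinkiewicz and Zygmund:
\begin{equation}
\mathbb{E}\Big\|\sum_{i}\gamma_{i}f_{i}\Big\|_{p}^{p}=\mathbb{E}|\gamma_{1}|^{p}\,\|F\|_{p}^{p}.\label{eq:gauss}
\end{equation}

\subsection{Convex sets of non-negative functions}

In the next two lemmas, functions are defined on a probability space. The first is a well-known variant of Koml\'os' theorem.

\begin{lem}[{\cite[Lemma A1.1]{DS}}]\label{lem:komlos}
Let $(h_{k})$ be non-negative measurable functions whose convex hull is bounded in measure. There are $h_{l}'\in\mathrm{conv}\{h_{k}:k\ge l\}$ that converge a.e. to a finite function.
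\end{lem}

The second is false for $r=1$. We shall use it with $r=p/2$.

\begin{lem}\label{lem:noloss}
Let $0<r<\infty$, $r\neq1$. Let $\KK$ be a convex set of non-negative functions such that $\alpha\le\int h^{r}\le\beta<\infty$ for all $h\in\KK$. Then every a.e. limit of a sequence in $\KK$ satisfies the same inequalities.
\end{lem}

\begin{proof}
If $r>1$, the sequence converges weakly in $L^{r}$. By Mazur's lemma, its limit is a norm limit of elements of $\KK$.

If $r<1$, it suffices to show that $\{h^{r}:h\in\KK\}$ is uniformly integrable. Otherwise there are $\delta>0$, functions $h_{i}\in\KK$ and pairwise disjoint sets $E_{i}$ with $\int_{E_{i}}h_{i}^{r}\ge\delta$ for all $i\ge1$. Then
\[
\beta\ge\int\Big(\frac{h_{1}+\dots+h_{N}}{N}\Big)^{r}\ge N^{1-r}\delta
\]
for every $N$, which is impossible.
\end{proof}

\section{The quadratic variation of an intertwiner}

In this section $\nu$ is a probability, $\mu$ may be infinite, and no ergodicity is assumed. Let $A:\mathcal{S}\to L^{0}(\nu)$ be an intertwiner. For $C\in\CC$, set
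\[
\KK(C):=\big\{|AF|^{2}:F\text{ a finite family in }\mathcal{S},\ |F|=1_{C}\big\}.
\]
This set is convex: concatenate the families $\sqrt{t}\,F$ and $\sqrt{1-t}\,F'$. Convexity will let us average along the dynamics without losing any estimate.

\subsection{Construction}

\begin{prop}\label{prop:Q}
Assume that each $\KK(C)$ is bounded in measure. There is a measurable family $(Q_{y})_{y\in Y}$ of Radon measures on $X$ such that:
\begin{enumerate}
\item $Q_{Sy}=Q_{y}\circ T^{-1}$ for a.e. $y$;
\item for each $C\in\CC$, the function $y\mapsto Q_{y}(C)$ is the a.e. limit of a sequence in $\KK(C)$.
\end{enumerate}
\end{prop}

\begin{proof}
For a finite partition $P$ of $X$ into clopen sets, put
\[
q_{P}(C):=\sum_{E\in P}|A1_{E\cap C}|^{2}\in\KK(C).
\]
The map $q_{P}$ is additive on those sets of $\CC$ that are unions of cells of $P$. Since $A$ is an intertwiner,
\begin{equation}
q_{P}(C)\circ S=q_{T^{-1}P}(T^{-1}C).\label{eq:shift}
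\end{equation}
Enumerate $\CC=\{C_{1},C_{2},\dots\}$. Let $P_{k}$ be generated by the sets $T^{n}C_{j}$ with $0\le n<k$ and $j\le k$, and set
\[
q_{k}(C):=\frac{1}{k}\sum_{n=0}^{k-1}q_{T^{-n}P_{k}}(C)\in\KK(C).
\]
Each of $C_{1},\dots,C_{k}$ is a union of cells of every partition in this sum. So, for disjoint $C,C'\in\CC$, we have $q_{k}(C\cup C')=q_{k}(C)+q_{k}(C')$ as soon as $k$ is large. By \eqref{eq:shift},
\begin{equation}
q_{k}(C)\circ S-q_{k}(T^{-1}C)=\frac{1}{k}\Big(q_{T^{-k}P_{k}}(T^{-1}C)-q_{P_{k}}(T^{-1}C)\Big).\label{eq:telescope}
\end{equation}

Apply Lemma \ref{lem:komlos} successively for $C_{1},C_{2},\dots$. Taking convex combinations of tails preserves a.e. convergence. A diagonal argument therefore gives $q_{l}'\in\mathrm{conv}\{q_{k}:k\ge l\}$, with weights that do not depend on $C$, such that $q_{l}'(C)$ converges a.e. to a finite limit for every $C\in\CC$. Call this limit $Q_{y}(C)$. As $\CC$ is countable, $Q_{y}$ is finitely additive for a.e. $y$, and thus defines a Radon measure. This proves (2).

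Finally, \eqref{eq:telescope} and convexity give
\[
|q_{l}'(C)\circ S-q_{l}'(T^{-1}C)|\le\frac{2}{l}\,h_{l}\quad\text{for some }h_{l}\in\KK(T^{-1}C).
\]
The right-hand side tends to $0$ in measure, which proves (1).
\end{proof}

We call any such family a \emph{quadratic variation} of $A$.

\begin{example}
For the Poisson integral, $I_{1}(1_{E})=N(E)-\mu(E)$. Along a fine sequence of partitions of $C$, the sums $\sum_{E}(N(E)-\mu(E))^{2}$ converge a.s. to $N(C)$. So the Poisson point process is a quadratic variation of $I_{1}$.
\end{example}

\subsection{Atoms}

\begin{prop}\label{prop:atoms}
Let $1\le p<\infty$, $p\neq2$, and $r:=p/2$. Assume that $\|Af\|_{p}\le b\|f\|_{p}$ for all $f\in\mathcal{S}$, and that $\|Af\|_{p}\ge a\|f\|_{p}$ for those $f\in\mathcal{S}$ that vanish outside a given $D\in\CC$. Then $A$ has a quadratic variation $(Q_{y})$, and
\[
a^{p}\mu(D)\le\int_{Y}Q_{y}(D)^{r}\,\nu(dy)\le b^{p}\mu(D).
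\]
The measure
\[
\Lambda(C):=\int_{Y}\sum_{x\in C}Q_{y}(\{x\})^{r}\,\nu(dy)
\]
satisfies $\Lambda\le b^{p}\mu$ and $\Lambda(D)\ge a^{p}\mu(D)$. If $p<2$, then $Q_{y}$ is purely atomic for a.e. $y$.
\end{prop}

\begin{proof}
Apply the hypotheses to $\sum\gamma_{i}f_{i}$ and use \eqref{eq:gauss}. Every $h\in\KK(C)$ satisfies $\int h^{r}d\nu\le b^{p}\mu(C)$, and also $\int h^{r}d\nu\ge a^{p}\mu(C)$ if $C\subset D$. So Proposition \ref{prop:Q} applies, and by Lemma \ref{lem:noloss} the same inequalities hold for $y\mapsto Q_{y}(C)$.

Let $(P_{k})$ be a fine sequence of partitions of $C$. Summing over the cells, we get
\begin{equation}
\int_{Y}\sum_{E\in P_{k}}Q_{y}(E)^{r}\,\nu(dy)\ \begin{cases}
\le b^{p}\mu(C),\\
\ge a^{p}\mu(C) & \text{if }C\subset D.
\end{cases}\label{eq:cells}
\end{equation}
For a finite measure $\rho$ on $C$, consider $v_{k}:=\sum_{E\in P_{k}}\rho(E)^{r}$ and $v:=\sum_{x}\rho(\{x\})^{r}$. Finitely many points are eventually separated by $P_{k}$, so $\liminf v_{k}\ge v$.

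If $r>1$, then $v_{k}$ decreases to $v$. Indeed, for large $k$, every cell that contains no atom of mass at least $\epsilon$ has mass at most $2\epsilon$. Such cells contribute at most $(2\epsilon)^{r-1}\rho(C)$, while the other cells shrink to finitely many atoms.

If $r<1$, then $v_{k}$ increases. When $\rho$ is purely atomic, $v_{k}\le v$ by subadditivity, so the limit is $v$. When its continuous part $\rho^{c}$ is non-zero,
\[
v_{k}\ge\rho^{c}(C)\Big(\max_{E\in P_{k}}\rho^{c}(E)\Big)^{r-1}\to\infty.
\]

Now let $k\to\infty$ in \eqref{eq:cells}, by dominated convergence if $r>1$ and by monotone convergence if $r<1$. This gives the last assertion, and the bounds for $\Lambda$ on $\CC$. The upper bound extends to Borel sets.
\end{proof}

\section{$L^{p}$-rigidity and entropy}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $(X,\mu,T)$ and $(Y,\nu,S)$ be ergodic probability preserving systems and let $1\le p<\infty$, $p\neq2$. Assume that an intertwiner $A:L^{p}(\mu)\to L^{p}(\nu)$ satisfies
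\[
a\|f\|_{p}\le\|Af\|_{p}\le b\|f\|_{p},\qquad a>0.
\]
Then $T$ is a virtual factor of $S$, of a degree $n$ such that $n^{|1/p-1/2|}\le b/a$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:atoms} with $D=X$. The total mass of $Q_{y}$ is an $S$-invariant function. So is the number of its atoms of mass greater than a given rational. By ergodicity, the total mass $t$, the distinct masses $s_{1}>s_{2}>\cdots$ of the atoms, and their finite multiplicities $n_{1},n_{2},\dots$ are the same for a.e. $y$. The proposition gives
\[
a^{p}\le t^{r}\le b^{p},\qquad a^{p}\le\sum_{j}n_{j}s_{j}^{r}\le b^{p}.
\]
In particular there are atoms. For each $j$, the sets $Z(y):=\{x:Q_{y}(\{x\})=s_{j}\}$ satisfy the hypotheses of Lemma \ref{lem:sets}, because $m\le s_{j}^{-r}\Lambda\le s_{j}^{-r}b^{p}\mu$. So $T$ is a virtual factor of $S$ of degree $n_{j}$.

Let $n:=\min_{j}n_{j}$. If $r<1$, then $\sum_{j}n_{j}s_{j}=t$, and
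\[
b^{p}\ge\sum_{j}n_{j}^{1-r}(n_{j}s_{j})^{r}\ge n^{1-r}t^{r}\ge n^{1-r}a^{p}.
\]
If $r>1$, then $\sum_{j}n_{j}s_{j}\le t$, and
\[
a^{p}\le\sum_{j}n_{j}^{1-r}(n_{j}s_{j})^{r}\le n^{1-r}t^{r}\le n^{1-r}b^{p}.
\]
In both cases $n^{|1-p/2|}\le(b/a)^{p}$.
\end{proof}

In particular, $T$ is a true factor of $S$ as soon as $b/a<2^{|1/p-1/2|}$.

\subsection{Entropy and Bernoulli shifts}

\begin{cor}\label{cor:entropy}
Under the hypotheses of Theorem \ref{thm:main}:
\begin{itemize}
\item $h(T)\le h(S)$;
\item if $S$ is a $K$-automorphism, so is $T$;
\item if $S$ is Bernoulli, so is $T$.
\end{itemize}
Consequently, if $T$ and $S$ are similar on $L^{p}$ they have the same entropy, and they are isomorphic if one of them is Bernoulli.
\end{cor}

\begin{proof}
Let $\widetilde{S}$ be an ergodic $n$-point extension of $S$ that has $T$ as a factor. By the Abramov-Rokhlin formula, $h(T)\le h(\widetilde{S})=h(S)$.

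Assume now that $S$ is weakly mixing. The map $A$, complexified if necessary, is injective and preserves eigenvalues, so $T$ is weakly mixing. If $g$ is an eigenfunction of $\widetilde{S}$ of modulus $1$, with eigenvalue $\lambda$, then $\prod_{i}g(y,i)$ is an eigenfunction of $S$ with eigenvalue $\lambda^{n}$. Hence $\lambda^{n}=1$, and all eigenfunctions of $\widetilde{S}^{n}$ are invariant. An ergodic component $S'$ of $\widetilde{S}^{n}$ is therefore a weakly mixing finite extension of $S^{n}$, and it has $T^{n}$ as a factor.

If $S$ is $K$, the Pinsker factor of $S'$ is independent of the base. It is thus finite, and trivial by weak mixing. So $S'$, $T^{n}$ and $T$ are $K$.

If $S$ is Bernoulli, so is $S'$, by Rudolph's theorem that a weakly mixing finite extension of a Bernoulli shift is Bernoulli \cite{Rud78}. We conclude with Ornstein's theorems \cite{Orn}: factors and roots of Bernoulli shifts are Bernoulli, and entropy classifies Bernoulli shifts.
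\end{proof}

\begin{example}
The Poisson suspensions over $(X,c\mu,T)$, $c>0$, are all spectrally isomorphic, through their Fock space structure. Their entropy is proportional to $c$ \cite{JMRR}. When it is positive and finite and the suspensions are ergodic, no two of them are similar on $L^{p}$, $p\neq2$.

The theorem also separates systems of zero entropy. An ergodic probability preserving $T$ is always spectrally isomorphic to $T^{-1}$. If the two are disjoint, they are not similar on $L^{p}$, $p\neq2$, since a virtual factor yields a joining other than the product.
\end{example}

\subsection{Topological entropy}

\begin{thm}\label{thm:top}
Let $T$ and $S$ be homeomorphisms of compact metrizable spaces $X_{0}$ and $Y$. If there is a bounded linear surjection $W:C(Y)\to C(X_{0})$ with $WU_{S}=U_{T}W$, then $h_{\mathrm{top}}(T)\le h_{\mathrm{top}}(S)$. If $W$ is invertible, the two entropies are equal.
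\end{thm}

\begin{proof}
Let $\mu$ be an ergodic $T$-invariant probability of positive entropy; it is non-atomic. The transpose $W'$ acts on measures, is bounded below, and intertwines the push-forwards by $T$ and $S$.

As $P$ ranges over the finite Borel partitions of $X_{0}$, the measures $\sum_{E\in P}|W'(1_{E}\mu)|$ form an upward directed family, with masses at most $\|W\|$. This family is permuted by $S$. Its supremum is therefore a non-zero finite $S$-invariant measure, which we normalize to a probability $\nu$. We have $W'(f\mu)\ll\nu$ for simple $f$, hence for all $f\in L^{1}(\mu)$. So
\[
Af:=\frac{dW'(f\mu)}{d\nu}
\]
defines an intertwining embedding of $L^{1}(\mu)$ into $L^{1}(\nu)$.

Apply Proposition \ref{prop:atoms} with $p=1$ to a model $X$ of $(X_{0},\mu,T)$, with $D=X$. The sets $Z(y):=\{x:Q_{y}(\{x\})>\epsilon\}$ are finite, and for small $\epsilon$ they are non-empty with positive probability. Also $m\le\epsilon^{-1/2}\Lambda$. By Lemma \ref{lem:sets}, $(X,\mu,T)$ is a virtual factor of $(Y,\nu(\cdot\mid Y_{n}),S)$ for some $n$. Hence $h_{\mu}(T)\le h_{\nu(\cdot\mid Y_{n})}(S)$, and the variational principle gives the result.
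\end{proof}

\section{Spectral isomorphisms and convergence in measure}

In this section, $T$ and $S$ are ergodic and preserve probabilities.

\begin{thm}\label{thm:soft}
Let $A:L^{2}(\mu)\to L^{2}(\nu)$ be a bounded intertwiner. Assume that, for every bounded sequence $(f_{k})$ in $L^{2}(\mu)$,
\[
f_{k}\to0\text{ in measure}\iff Af_{k}\to0\text{ in measure}.
\]
Then $T$ is a virtual factor of $S$.
\end{thm}

\begin{proof}
On bounded subsets of $L^{2}$, convergence in measure is convergence in $L^{1}$. So for each $\epsilon>0$ there is $L_{\epsilon}$ such that, for all $f\in L^{2}(\mu)$,
\[
\|Af\|_{1}\le\epsilon\|f\|_{2}+L_{\epsilon}\|f\|_{1},\qquad\|f\|_{1}\le\epsilon\|f\|_{2}+L_{\epsilon}\|Af\|_{1}.
\]
Indeed, unit vectors violating one of these with $L_{\epsilon}=1,2,\dots$ would contradict the hypothesis. Apply these inequalities to $\sum\gamma_{i}f_{i}$ and take expectations. By \eqref{eq:gauss} and $\mathbb{E}|\gamma_{1}|\ge1/2$, they hold for finite families $F$, with $2\epsilon$ in place of $\epsilon$.

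Every $h\in\KK(C)$ satisfies $\int h\,d\nu\le\|A\|^{2}\mu(C)$. Thus a quadratic variation $(Q_{y})$ exists, and the functions $h^{1/2}$ are uniformly integrable. Passing to the limit, we get for all $C\in\CC$:
\begin{align}
\int_{Y}Q_{y}(C)\,\nu(dy) & \le\|A\|^{2}\mu(C),\label{eq:s1}\\
\int_{Y}Q_{y}(C)^{1/2}\,\nu(dy) & \le2\epsilon\mu(C)^{1/2}+L_{\epsilon}\mu(C),\label{eq:s2}\\
1 & \le2\epsilon+L_{\epsilon}\int_{Y}Q_{y}(X)^{1/2}\,\nu(dy).\label{eq:s3}
\end{align}
By \eqref{eq:s3} and ergodicity, $Q_{y}\neq0$ a.e.

Let us show that the continuous part $Q_{y}^{c}$ vanishes. Take a fine sequence $(P_{k})$ of partitions of $X$ and $0<\theta<1$. Let $\Gamma_{k}$ be the random set obtained by keeping each cell of $P_{k}$ independently with probability $\theta$. Then $\mathbb{E}\mu(\Gamma_{k})=\theta$. For fixed $y$, the variable $Q_{y}^{c}(\Gamma_{k})$ has mean $\theta Q_{y}^{c}(X)$ and variance at most $\sum_{E\in P_{k}}Q_{y}^{c}(E)^{2}$, which tends to $0$. Take expectations in \eqref{eq:s2} with $C=\Gamma_{k}$. Jensen's inequality and Fatou's lemma give
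\[
\theta^{1/2}\int_{Y}Q_{y}^{c}(X)^{1/2}\,\nu(dy)\le2\epsilon\theta^{1/2}+L_{\epsilon}\theta.
\]
Divide by $\theta^{1/2}$, let $\theta\to0$ and then $\epsilon\to0$. We obtain $Q_{y}^{c}=0$ a.e.

So, for small $\delta>0$, the finite sets $Z(y):=\{x:Q_{y}(\{x\})>\delta\}$ are a.e. non-empty. By \eqref{eq:s1}, $m\le\delta^{-1}\|A\|^{2}\mu$, and Lemma \ref{lem:sets} applies.
\end{proof}

\begin{cor}\label{cor:moments}
Let $W:L^{2}(\mu)\to L^{2}(\nu)$ be a bounded invertible intertwiner. Assume that the families
\[
\{|Wf|^{2}:\|f\|_{\infty}\le1\}\quad\text{and}\quad\{|W^{-1}g|^{2}:\|g\|_{\infty}\le1\}
\]
are uniformly integrable. Then each of $T$ and $S$ is a virtual factor of the other. The assumption holds if $W$ and $W^{-1}$ both map $L^{\infty}$ into $\bigcup_{q>2}L^{q}$.
\end{cor}

\begin{proof}
Let $A$ be the transpose of $W^{-1}$. It is an intertwiner, because the transpose of a Koopman operator is its inverse. If $(f_{k})$ is bounded in $L^{2}$ and tends to $0$ in measure, then for every $\delta>0$,
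\begin{align*}
\|Af_{k}\|_{1} & =\sup_{\|g\|_{\infty}\le1}\Big|\int_{X}f_{k}\,W^{-1}g\,d\mu\Big|\\
 & \le\delta\|W^{-1}\|+\|f_{k}\|_{2}\sup_{\|g\|_{\infty}\le1}\|1_{|f_{k}|>\delta}W^{-1}g\|_{2},
\end{align*}
and the last term tends to $0$. So $Af_{k}\to0$ in measure. The same holds for $A^{-1}$, and Theorem \ref{thm:soft} applies to both.

For the last sentence, the sets $\{f:\|Wf\|_{2+1/k}\le k\}$ are closed, convex and symmetric, and they cover $L^{\infty}$. By Baire's theorem, $W$ is bounded from $L^{\infty}$ to some $L^{q}$ with $q>2$. The same holds for $W^{-1}$.
\end{proof}

\begin{cor}\label{cor:orlicz}
Let $M$ be a finite, $\Delta_{2}$-regular Young function such that $M(t)/t^{2}$ tends to $0$ or to $\infty$ as $t\to\infty$. If $T$ and $S$ are similar on the Orlicz space $L^{M}$, then each is a virtual factor of the other.
\end{cor}

\begin{proof}
Let $A$ be the similarity. Every bounded operator between Banach lattices satisfies Krivine's inequality $\big\| |AF|\big\|\le\kappa\big\| |F|\big\|$, with $\kappa$ independent of the finite family $F$ \cite[Theorem 1.f.14]{LT}. Take $f$ bounded and $F=(N^{-1/2}f\circ T^{n})_{0\le n<N}$. By Birkhoff's theorem, $|F|\to\|f\|_{2}$ boundedly a.e., and $|AF|\to\|Af\|_{2}\in[0,\infty]$ a.e. Hence $\|Af\|_{2}\le\kappa\|f\|_{2}$. This extends to $L^{M}\cap L^{2}$ by truncation, and the same argument applies to $A^{-1}$. So $A$ induces a bounded invertible intertwiner of $L^{2}$.

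If $M(t)/t^{2}\to0$, then $L^{2}\subset L^{M}$, and on bounded subsets of $L^{2}$ convergence in measure is convergence in $L^{M}$. Theorem \ref{thm:soft} applies. If $M(t)/t^{2}\to\infty$, bounded subsets of $L^{M}$ have uniformly integrable squares, and Corollary \ref{cor:moments} applies.
\end{proof}

\section{$L^{\Phi}(\mu)$-rigidity}

In this section $\mu$ is infinite. All equivalent norms on $L^{\Phi}(\mu)$ serve equally well, so we use
\[
\|f\|:=\inf\{\|f_{1}\|_{1}+\|f_{2}\|_{2}:f=f_{1}+f_{2}\},
\]
which is equivalent to the Orlicz and Poisson-Orlicz norms (see \cite{Roy}). The dual space is $L^{2}(\mu)\cap L^{\infty}(\mu)$, with norm $\max(\|g\|_{2},\|g\|_{\infty})$.

\subsection{A converse to Urbanik's theorem}

Following \cite{JRR}, a \emph{$T$-point process} on a probability preserving system $(Y,\nu,S)$ is a measurable family $(N_{y})$ of simple counting measures on $X$ such that $N_{Sy}=N_{y}\circ T^{-1}$. Its \emph{intensity} is the measure $\int_{Y}N_{y}\,\nu(dy)$.

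\begin{thm}\label{thm:converse}
Let $T$ be ergodic and $\nu$ a probability. If there is an intertwining embedding $A:L^{\Phi}(\mu)\to L^{1}(\nu)$, then $(Y,\nu,S)$ carries a $T$-point process of intensity $c\mu$, for some $0<c<\infty$.
\end{thm}

\begin{proof}
Fix $D\in\CC$ with $\mu(D)>0$. We have $\|f\|\le\|f\|_{1}$ for all $f$, and $\|f\|_{1}\le\max(1,\mu(D)^{1/2})\|f\|$ when $f$ vanishes outside $D$. So Proposition \ref{prop:atoms} applies with $p=1$ and some $a>0$. Since $\Lambda(D)>0$, there is $\epsilon>0$ such that $Z(y):=\{x:Q_{y}(\{x\})>\epsilon\}$ is non-empty with positive probability. Let $N_{y}$ be the counting measure on $Z(y)$. Its intensity is at most $\epsilon^{-1/2}b\mu$, and we conclude by Lemma \ref{lem:sets}.
\end{proof}

\subsection{Similarity on $L^{\Phi}$}

The Poisson process has infinitely many points, so in infinite measure the atoms of a quadratic variation need not form a finite extension. To get finitely many points, we work on the dual space.

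\begin{thm}\label{thm:PO}
Let $(X,\mu,T)$ and $(Y,\nu,S)$ be ergodic, with $\mu$ and $\nu$ infinite. If they are similar on $L^{\Phi}$, then each is a virtual factor of the other.
\end{thm}

\begin{proof}
By symmetry, it is enough to show that $T$ is a virtual factor of $S$. Let $A:L^{\Phi}(\mu)\to L^{\Phi}(\nu)$ be the similarity. The transpose of $A^{-1}$ is a weak$^{*}$ continuous intertwiner
\[
B:L^{2}(\mu)\cap L^{\infty}(\mu)\to L^{2}(\nu)\cap L^{\infty}(\nu),\qquad\int_{Y}Af\cdot Bg\,d\nu=\int_{X}fg\,d\mu.
\]
Let $\kappa$ be its norm.

\emph{Step 1: a kernel.} Put $\rho_{y}(C):=B1_{C}(y)$ for $C\in\CC$. Let $P$ be a finite partition of $C$ into elements of $\CC$, and consider the functions $B(\sum_{E\in P}\theta_{E}1_{E})$ with $|\theta_{E}|=1$. Their $L^{\infty}$-bound, used for a countable dense set of coefficients, gives
\begin{equation}
\sum_{E\in P}|\rho_{y}(E)|\le\kappa\max(1,\mu(C)^{1/2})\quad\text{for a.e. }y.\label{eq:k1}
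\end{equation}
Their $L^{2}$-bound, averaged over random signs, gives
\begin{equation}
\int_{Y}\sum_{E\in P}|\rho_{y}(E)|^{2}\,\nu(dy)\le\kappa^{2}\max(1,\mu(C)).\label{eq:k2}
\end{equation}
As $\CC$ is countable, for a.e. $y$ the map $\rho_{y}$ is finitely additive and satisfies \eqref{eq:k1} for all $C$ and $P$. It thus extends to a signed or complex measure on each $C\in\CC$, and $\rho_{Sy}=\rho_{y}\circ T^{-1}$. Apply \eqref{eq:k1} to shrinking neighborhoods of finitely many points. Since $\mu$ is non-atomic, we get
\begin{equation}
\sum_{x\in X}|\rho_{y}(\{x\})|\le\kappa.\label{eq:k3}
\end{equation}

\emph{Step 2: there are atoms.} Suppose that $\rho_{y}$ has no atom, for a.e. $y$. Fix $C\in\CC$ with $\mu(C)>0$ and a fine sequence $(P_{k})$ of partitions of $C$. Set
\[
w_{k}:=\sum_{E\in P_{k}}|A1_{E}|,\qquad g_{k}(y):=\max_{E\in P_{k}}|\rho_{y}(E)|.
\]
The sequence $(w_{k})$ increases, and $\|w_{k}\|\le\|A\|\sum_{E}\mu(E)=\|A\|\mu(C)$. By monotone convergence, its limit $w$ belongs to $L^{\Phi}(\nu)$. The sequence $(g_{k})$ tends to $0$ a.e., and it is bounded in $L^{\infty}(\nu)$ and in $L^{2}(\nu)$ by \eqref{eq:k1} and \eqref{eq:k2}. Split $w$ into an $L^{1}$-part and an $L^{2}$-part. Dominated convergence for the first and weak convergence for the second give $\int wg_{k}\,d\nu\to0$. This contradicts
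\[
\mu(C)=\sum_{E\in P_{k}}\int_{Y}A1_{E}\cdot B1_{E}\,d\nu\le\int_{Y}wg_{k}\,d\nu.
\]

\emph{Step 3: the extension.} Choose $\epsilon>0$ such that $Z(y):=\{x:|\rho_{y}(\{x\})|>\epsilon\}$ is non-empty on a set of positive measure. By \eqref{eq:k3} and ergodicity, $\#Z(y)$ is a.e. equal to a finite constant $n\ge1$. By \eqref{eq:k2} and Fatou's lemma along a fine sequence of partitions, the measure $m$ of Lemma \ref{lem:sets} is finite on $\CC$.

It remains to check that $m\ll\mu$. Let $H$ be a compact $\mu$-null set, the decreasing intersection of sets $C_{k}\in\CC$. Then $B1_{C_{k}}\to0$ weak$^{*}$, while $B1_{C_{k}}(y)\to\rho_{y}(H)$ boundedly. So $\rho_{y}(H)=0$ a.e. The same holds for each $H\cap C$, $C\in\CC$. Hence the restriction of $\rho_{y}$ to $H$ vanishes for a.e. $y$, and $m(H)=0$. By inner regularity $m\ll\mu$, and Lemma \ref{lem:sets} applies.
\end{proof}

The constant $c$ in the definition of a virtual factor is needed here, because $L^{\Phi}(c\mu)=L^{\Phi}(\mu)$ with equivalent norms. For the same reason, entropies can only be recovered up to a multiplicative constant.

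\begin{cor}
Under the hypotheses of Theorem \ref{thm:PO}:
\begin{itemize}
\item the Krengel entropies of $T$ and $S$ are both zero, both positive and finite, or both infinite;
\item the same holds for the entropies of their Poisson suspensions;
\item if $T$ and $S$ are rationally ergodic, the ratio of their return sequences has a positive finite limit.
\end{itemize}
\end{cor}

\begin{proof}
Let $h$ be either entropy. It is homogeneous in the measure and does not increase under factor maps. It is unchanged by a finite extension: for Krengel entropy this follows by inducing, and relative Poisson entropy equals relative Krengel entropy. We refer to \cite{JMRR} for these facts. So $c\,h(T)\le h(S)$ and $c'h(S)\le h(T)$ for some $c,c'>0$.

The last point holds for any two rationally ergodic transformations with a common extension \cite[Section 3.3]{Aar}.
\end{proof}

\section{Optimality}\label{sec:examples}

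We return to probability measures and use Rudolph's method for building examples \cite{Rud79}. Let $R$ be Chacon's transformation on $\Omega$. It is weakly mixing and has minimal self-joinings of all orders \cite{JRS}. This means that, in an ergodic joining of at most countably many copies of $R$, the coordinates fall into mutually independent classes, and two coordinates in the same class differ by a fixed power of $R$. The symmetric group $\mathfrak{S}_{n}$ acts on $\Omega^{n}$ and commutes with $R^{\times n}$.

\subsection{The degree}

\begin{example}
Let $T=R$, $S=R^{\times n}/\mathfrak{S}_{n}$ and
\[
Af(\omega):=\int f+n^{-1/2}\sum_{i=1}^{n}\Big(f(\omega_{i})-\int f\Big).
\]
For centered $f$, the Marcinkiewicz-Zygmund inequality compares $\|\sum_{i}f(\omega_{i})\|_{p}$ with $\|(\sum_{i}|f(\omega_{i})|^{2})^{1/2}\|_{p}$, up to constants depending only on $p$. The latter lies between $n^{1/p}\|f\|_{p}$ and $n^{1/2}\|f\|_{p}$. So $A$ is an intertwining embedding with $b/a\le C_{p}\,n^{|1/p-1/2|}$.

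Suppose $T$ is a virtual factor of $S$ of degree $k$. We get sets $Z(\omega)$ of at most $k$ points, symmetric in $\omega\in\Omega^{n}$, and a joining of $R^{\times n}$ with $R$ carried by $\{(\omega,x):x\in Z(\omega)\}$. We may take this joining ergodic. It is not the product, so $x=R^{j}\omega_{i}$ for some fixed $i$ and $j$. By symmetry, $Z(\omega)$ contains $R^{j}\omega_{1},\dots,R^{j}\omega_{n}$, and $k\ge n$. The exponent in Theorem \ref{thm:main} is therefore sharp.
\end{example}

\subsection{Finite extensions are needed}

The next example is Sunada's construction of isospectral manifolds \cite{Sun}, applied to Gassmann's pair of subgroups.

\begin{example}
In $G=\mathfrak{S}_{6}$, consider
\begin{align*}
H_{1} & :=\{1,(12)(34),(13)(24),(14)(23)\},\\
H_{2} & :=\{1,(12)(34),(12)(56),(34)(56)\},
\end{align*}
and let $T_{i}:=R^{\times6}/H_{i}$. The two subgroups meet each conjugacy class in the same number of elements. So the representations $\mathbb{Q}[G/H_{1}]$ and $\mathbb{Q}[G/H_{2}]$ have the same character, and are isomorphic. With $e_{i}:=\frac{1}{4}\sum_{g\in H_{i}}g$, this provides $u\in e_{2}\mathbb{Q}[G]e_{1}$ and $v\in e_{1}\mathbb{Q}[G]e_{2}$ such that $vu=e_{1}$ and $uv=e_{2}$. The group algebra acts on $L^{p}(\Omega^{6})$ by bounded intertwiners, and the range of $e_{i}$ is $L^{p}(\Omega^{6}/H_{i})$. Hence $T_{1}$ and $T_{2}$ are similar on every $L^{p}$.

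By minimal self-joinings, the only factor maps from $R^{\times6}$ to $R$ are $\omega\mapsto R^{j}\omega_{i}$. Now $H_{1}$ fixes an index and $H_{2}$ fixes none. So $R$ is a factor of $T_{1}$ but not of $T_{2}$, and $T_{1}$ is not a factor of $T_{2}$.
\end{example}

\subsection{There may be no common finite extension}

We first prove a partial converse to Theorem \ref{thm:main}, by Pe\l czy\'nski's decomposition method.

\begin{prop}\label{prop:weak}
Let $T$ and $S$ be probability preserving, each a factor of the other. Assume that $S$ is isomorphic to its infinite Cartesian power $S^{\times\NN}$. Then $T$ and $S$ are similar on $L^{p}$ for all $1<p<\infty$.
\end{prop}

\begin{proof}
By duality we may assume $p\ge2$. We consider spaces equipped with an operator and two norms, a $p$-norm and a $2$-norm. Isomorphisms, denoted $\simeq$, and projections are required to commute with the operators and to be bounded for both norms.

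For such a space $V$, let $\Sigma V$ be the space of sequences $(f_{i})$ in $V$ with finite $p$-norm
\[
\Big(\sum_{i}\|f_{i}\|_{p}^{p}\Big)^{1/p}+\Big(\sum_{i}\|f_{i}\|_{2}^{2}\Big)^{1/2},
\]
the second term being its $2$-norm. The operation $\Sigma$ respects isomorphisms and finite direct sums, and $\Sigma V\simeq V\oplus\Sigma V\simeq\Sigma V\oplus\Sigma V$.

Let $V_{S}$ and $V_{T}$ be the spaces of centered functions in $L^{p}(\nu)$ and $L^{p}(\mu)$. By Rosenthal's inequality \cite{Ros}, the above $p$-norm is equivalent to $\|\sum_{i}f_{i}(y_{i})\|_{L^{p}(\nu^{\otimes\NN})}$ on $\Sigma V_{S}$. The map $g\mapsto(\mathbb{E}[g\mid y_{i}]-\mathbb{E}g)_{i}$ is bounded from $L^{2}$ to $\ell^{2}(L^{2})$ and from $L^{\infty}$ to $\ell^{\infty}(L^{\infty})$, hence from $L^{p}$ to $\ell^{p}(L^{p})$. As $S^{\times\NN}$ is isomorphic to $S$, it follows that $\Sigma V_{S}$ is isomorphic to a complemented subspace of $V_{S}$.

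Conditional expectations make each of $V_{S}$ and $V_{T}$ complemented in the other. So $V_{T}\simeq\Sigma V_{S}\oplus V'$ and $V_{S}\simeq V_{T}\oplus V''$ for some $V'$ and $V''$. Then
\begin{align*}
V_{T} & \simeq\Sigma V_{S}\oplus\Sigma V_{S}\oplus V'\simeq\Sigma V_{S}\oplus V_{T},\\
\Sigma V_{S} & \simeq V_{T}\oplus\Sigma V_{T}\oplus\Sigma V''\simeq V_{T}\oplus\Sigma V_{S}.
\end{align*}
Thus $V_{T}\simeq\Sigma V_{S}$. The case $T=S$ gives $V_{S}\simeq\Sigma V_{S}$, and it remains to add the constants.
\end{proof}

\begin{example}
Let $S:=R^{\times\NN}$ and $T:=S\times(R^{\times2}/\mathfrak{S}_{2})^{\times\NN}$. Then $T$ is a factor of $\widetilde{T}:=S\times(R^{\times2})^{\times\NN}$, which is isomorphic to $S$. By Proposition \ref{prop:weak}, $T$ and $S$ are similar on $L^{p}$ for $1<p<\infty$.

A common finite extension would give an ergodic joining of $S$ and $T$ with finite fibers over both. Lift it to an ergodic joining of $S$ and $\widetilde{T}$. Given the point of $S$, each coordinate of $\widetilde{T}$ takes finitely many values, so it is in the class of a coordinate of $S$. The point of $\widetilde{T}$ is then a function of the point of $S$, and so takes finitely many values given the point of $T$. This is false, since the fibers of $\widetilde{T}$ over $T$ are non-atomic.
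\end{example}

\begin{rem}
In Proposition \ref{prop:Q}, the intervals $\{0,\dots,k-1\}$ can be replaced by F\o lner sets. So Theorem \ref{thm:main}, and with it the invariance of entropy, holds for actions of any countably infinite amenable group. Proposition \ref{prop:weak} holds with the same proof for any countable group. Over a non-amenable group, all non-trivial Bernoulli shifts are factors of each other \cite{Bow}, and the one with base $[0,1]$ is isomorphic to its infinite power. They are therefore all similar on $L^{p}$ for $1<p<\infty$.
\end{rem}

\section{Conclusion}

The criteria of \cite{Roy} are instances of a general fact. Whichever equivalent norm is used on $L^{\Phi}(\mu)$, or on $L^{p}$ of a probability space with $1\le p<\infty$ and $p\neq2$, the Koopman operator of an ergodic transformation determines every property that is stable under ergodic finite extensions, factors and scaling of the measure. We leave two questions open. Does similarity on $L^{p}$ depend on the exponent, for $1<p<\infty$ and $p\neq2$? And does similarity on $L^{1}$ or on $L^{\Phi}$, where the proof of Proposition \ref{prop:weak} breaks down, force a common finite extension?

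\begin{thebibliography}{99}

\bibitem{Aar} J. Aaronson, \emph{An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.

\bibitem{Bow} L. Bowen, Finitary random interlacements and the Gaboriau-Lyons problem, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{JRS} A. del Junco, M. Rahe and L. Swanson, Chacon's automorphism has minimal self joinings, \emph{J. Analyse Math.} 37 (1980).

\bibitem{DS} F. Delbaen and W. Schachermayer, A general version of the fundamental theorem of asset pricing, \emph{Math. Ann.} 300 (1994).

\bibitem{ES} P. Enflo and T. W. Starbird, Subspaces of $L^{1}$ containing $L^{1}$, \emph{Studia Math.} 65 (1979).

\bibitem{FL} K. Fr\k{a}czek and M. Lema\'nczyk, A note on quasi-similarity of Koopman operators, \emph{J. London Math. Soc.} 82 (2010).

\bibitem{GW} E. Glasner and B. Weiss, Quasi-factors of zero-entropy systems, \emph{J. Amer. Math. Soc.} 8 (1995).

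\bibitem{Iwa} A. Iwanik, Positive entropy implies infinite $L^{p}$-multiplicity for $p>1$, in \emph{Ergodic theory and related topics III}, Lecture Notes in Math. 1514, Springer, 1992.

\bibitem{JMRR} \'E. Janvresse, T. Meyerovitch, E. Roy and T. de la Rue, Poisson suspensions and entropy for infinite transformations, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{JRR} \'E. Janvresse, E. Roy and T. de la Rue, Poisson suspensions and SuShis, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).

\bibitem{JMST} W. B. Johnson, B. Maurey, G. Schechtman and L. Tzafriri, Symmetric structures in Banach spaces, \emph{Mem. Amer. Math. Soc.}, no. 217 (1979).

\bibitem{Kal78} N. J. Kalton, The endomorphisms of $L_{p}$ $(0\le p\le1)$, \emph{Indiana Univ. Math. J.} 27 (1978).

\bibitem{Kal93} N. J. Kalton, Lattice structures on Banach spaces, \emph{Mem. Amer. Math. Soc.}, no. 493 (1993).

\bibitem{KL} D. Kerr and H. Li, Dynamical entropy in Banach spaces, \emph{Invent. Math.} 162 (2005).

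\bibitem{Lam} J. Lamperti, On the isometries of certain function-spaces, \emph{Pacific J. Math.} 8 (1958).

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces II}, Springer, 1979.

\bibitem{Orn} D. S. Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale Univ. Press, 1974.

\bibitem{Ros} H. P. Rosenthal, On the subspaces of $L^{p}$ $(p>2)$ spanned by sequences of independent random variables, \emph{Israel J. Math.} 8 (1970).

\bibitem{Roy} E. Roy, Poisson-Orlicz norm and infinite ergodic theory, arXiv:2110.01233.

\bibitem{Rud78} D. J. Rudolph, If a finite extension of a Bernoulli shift has no finite rotation factors, it is Bernoulli, \emph{Israel J. Math.} 30 (1978).

\bibitem{Rud79} D. J. Rudolph, An example of a measure preserving map with minimal self-joinings, and applications, \emph{J. Analyse Math.} 35 (1979).

\bibitem{Sun} T. Sunada, Riemannian coverings and isospectral manifolds, \emph{Ann. of Math.} 121 (1985).

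\end{thebibliography}

\end{document}
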